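\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Limit groups are not determined by their profinite completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We construct arbitrarily large finite families of pairwise non-isomorphic limit groups with the same profinite completion. We also show that a finitely presented residually finite group with the profinite completion of a limit group need not be residually free. The examples are obtained by gluing surfaces to tori. We classify the profinite completions of all such groups by means of their acylindrical actions on profinite trees.
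\end{abstract}

\section{Introduction}

A finitely generated residually finite group $\Gamma$ is called profinitely rigid if it is determined, among such groups, by its profinite completion $\wh\Gamma$ (see the surveys \cite{Bri,Reid}). For groups of negative curvature the evidence for rigidity has been growing. In particular, Xu \cite{Xu} has recently proved that lattices in $PSL_2(\mathbb C)$, with or without cusps, are distinguished from one another by their profinite completions.

Limit groups, that is, finitely generated fully residually free groups, are a standard test class for this problem \cite{BCR}. Wilton proved that free groups and surface groups are profinitely rigid among limit groups \cite{W18,W21}, and Fruchter and Morales \cite{FM} proved that direct products of free and surface groups are rigid among finitely presented residually free groups. The structure of the profinite completion of a limit group was studied in \cite{ZZ}. For the closely related graphs of free groups with cyclic edge groups there are detection results in \cite{AF,JSZ}. These works leave open whether every limit group is profinitely rigid, even among limit groups.

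The aim of this paper is to answer this question in the negative. Two extensions of centralizers of a free group are enough.

\begin{theorem}\label{limit}
Fix $N\geq 3$. For an integer $q$ coprime to $N$ put
$$L_q=\big\langle u_1,u_2,u_3,u_4,t,s \ \big|\ [\,[u_1,u_2],\,t\,]=1,\ \ [\,[u_1,u_2]^q\,t^N\,[u_3,u_4],\,s\,]=1\big\rangle .$$
The groups $L_q$ are limit groups and their profinite completions are all isomorphic, but $L_q\cong L_{q'}$ if and only if $q\equiv\pm q' \pmod N$.
\end{theorem}

Thus there are $\varphi(N)/2$ limit groups with one profinite completion, where $\varphi$ is Euler's function. The first example is the pair $L_1,L_2$ with $N=5$.

One may still hope that being a limit group is a profinite property. This fails too.

\begin{theorem}\label{not limit}
There exist a limit group $L$ and a finitely presented, torsion free, residually finite group $M$ such that $\wh M\cong\wh L$, but $M$ is not residually free. Moreover, $L$ and $M$ have isomorphic subgroups of finite index.
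\end{theorem}

All these groups belong to a class in which we can say exactly what the profinite completion remembers. Let $Y$ be a finite connected bipartite graph with at least one edge. We call its vertices of one colour \emph{torus vertices} and those of the other colour \emph{surface vertices}. Suppose that we are given
\begin{itemize}
\item for each torus vertex $v$, a free abelian group $A_v$ of finite rank at least $2$, and a non-zero element $a_e\in A_v$ for each edge $e$ at $v$;
\item for each surface vertex $w$, a compact connected oriented surface $\Sigma_w$ with $\chi(\Sigma_w)<0$, whose boundary components are indexed by the edges at $w$.
\end{itemize}
Let $z_e\in Q_w=\pi_1\Sigma_w$ represent the boundary component indexed by $e$, with the induced orientation. Form the graph of groups over $Y$ with vertex groups $A_v$, $Q_w$ and infinite cyclic edge groups identifying $z_e$ with $a_e$. We call its fundamental group a \emph{surface--torus group}. The groups $A_v$ are written additively, and the data of a second surface--torus group $\Gamma'$ are denoted by primes.

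\begin{theorem}\label{main}
Let $\Gamma$ and $\Gamma'$ be surface--torus groups.
\begin{enumerate}
\item[(i)] $\wh\Gamma\cong\wh{\Gamma'}$ if and only if $Y$ can be identified with $Y'$, preserving the colours of the vertices and the genera of the surfaces, in such a way that there are isomorphisms $f_v:\wh{A_v}\to\wh{A'_v}$ and units $\mu_w\in\wh\Z^\times$ with
\begin{equation}\label{twist}
f_v(a_e)=\mu_w\,a'_e\qquad\text{for every edge $e$ joining $v$ and $w$.}
\end{equation}
\item[(ii)] $\Gamma\cong\Gamma'$ if and only if this can be done with $f_v(A_v)=A'_v$ and $\mu_w=\pm1$ for all $v$ and $w$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{genus}
Up to isomorphism, only finitely many surface--torus groups have a given profinite completion, and any two of them have isomorphic subgroups of the same finite index.
\end{corollary}

The proof of Theorem \ref{main} rests on the method used by Zalesskii \cite{Z} for relatively hyperbolic virtually special groups, which goes back to Wilton and Zalesskii \cite{WZ17}. A separable splitting with malnormal edge groups gives an acylindrical action of the profinite completion on a profinite tree, and this action locates the abelian subgroups of higher rank. We then factor out these subgroups in open normal subgroups and find the surfaces by means of cup products. So the completion determines the tree, as it does for the JSJ decomposition of a $3$-manifold \cite{WZ19,Wilk}.

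The units $\mu_w$ come from the Galois action on the fundamental group of a punctured curve. Rescaling boundary curves by profinite units is the idea behind Wilkes' graph manifolds with isomorphic profinite fundamental groups \cite{Wilk}, which follow Hempel's Seifert fibred examples \cite{Hem}. This is the earlier work closest to ours. Those groups contain $F_2\times\Z$, which a limit group cannot contain. Our observation is that a single subgroup $\Z^2$, met by surfaces along two different slopes, already carries the phenomenon, and that this configuration occurs in limit groups.

All our examples contain $\Z^2$, so they say nothing about hyperbolic limit groups. The finiteness in Corollary \ref{genus} is claimed only among surface--torus groups.

\section{Preliminaries}

We collect here the facts about profinite trees and graphs of profinite groups that will be used. Our reference is \cite{R}. Subgroups of profinite groups are closed and homomorphisms between them are continuous.

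\begin{theorem}[{\cite[Sections 2.1, 2.4 and 4.1]{R}}]\label{trees}
Let a profinite group $G$ act on a profinite tree $S$ whose set of edges is closed.
\begin{enumerate}
\item[(a)] $S$ has no finite circuits. In particular, an edge is determined by its two vertices.
\item[(b)] The fixed point set of an element of $G$ is empty or a profinite subtree. In particular it is connected as a profinite graph.
\item[(c)] In a profinite subtree of $S$ with more than one vertex, every vertex is incident to an edge of the subtree.
\item[(d)] If $G$ acts freely, then $G$ is projective.
\end{enumerate}
\end{theorem}

Recall also that subgroups of free profinite groups are projective, whereas $\wh\Z^n$ is not projective for $n\geq2$.

\begin{definition}
A finite graph of finitely generated groups with fundamental group $\Gamma$ is \emph{efficient} if $\Gamma$ is residually finite, the vertex and edge groups are closed in the profinite topology of $\Gamma$, and this topology induces the full profinite topology on each of them.
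\end{definition}

In this case $\wh\Gamma$ is the profinite fundamental group of the graph of the profinite completions. It acts on the standard profinite tree $\wh T$, which contains the Bass--Serre tree $T$ of $\Gamma$ and has a closed set of edges. The stabilizers are the conjugates of the completed vertex and edge groups, and $U\backslash\wh T=(\Gamma\cap U)\backslash T$ for every open subgroup $U$ of $\wh\Gamma$ (see \cite[Chapter 6]{R}).

\begin{lemma}\label{gluing}
Let $(\G,Y)$ and $(\G',Y)$ be finite graphs of abstract (resp.\ profinite) groups, and let $\phi_m:\G(m)\to\G'(m)$, $m\in Y$, be isomorphisms that commute with the edge maps up to inner automorphisms of the vertex groups. Then there is an isomorphism of the abstract (resp.\ profinite) fundamental groups whose restriction to each vertex group $\G(v)$ is $\phi_v$ followed by a conjugation.
\end{lemma}

\begin{proof}
The abstract case is standard: the inner automorphisms are absorbed into the edge generators of the fundamental groupoid \cite[Section 2]{Bass}. The profinite fundamental group is the completion of the abstract one with respect to the normal subgroups of finite index that meet every vertex group in an open subgroup. The abstract isomorphism preserves this family.
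\end{proof}

The next lemma is well known; compare \cite[Section 10]{Wilk}.

\begin{lemma}\label{galois}
Let $\Sigma$ be a compact connected orientable surface with non-empty boundary and $\chi(\Sigma)<0$. Let $z_1,\dots,z_r\in\pi_1\Sigma$ represent its boundary components. For every $\mu\in\wh\Z^\times$ there is an automorphism of $\wh{\pi_1\Sigma}$ sending each $z_i$ to a conjugate of $z_i^\mu$.
\end{lemma}

\begin{proof}
If $\Sigma$ is a pair of pants, then $\wh{\pi_1\Sigma}$ is the \'etale fundamental group of $\mathbb P^1_{\overline\Q}\setminus\{0,1,\infty\}$. An element of $\mathrm{Gal}(\overline\Q/\Q)$ with cyclotomic character $\mu$ acts on it by an outer automorphism sending the conjugacy class of $z_i$ to that of $z_i^\mu$ \cite{Ih}. The cyclotomic character maps onto $\wh\Z^\times$, so this case follows.

In general, cut $\Sigma$ into pairs of pants. Apply Lemma \ref{gluing} to these automorphisms of the completed vertex groups and to the $\mu$-th power maps of the completed edge groups.
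\end{proof}

We also need the malnormality of boundary subgroups in the completion. It is a special case of the results of \cite[Section 3]{WZ17}, and has a short direct proof.

\begin{lemma}\label{malnormal}
With the same notation, put $P=\wh{\pi_1\Sigma}$ and $E=\bigsqcup_i P/\overline{\langle z_i\rangle}$. A non-trivial element of $P$ fixes at most one point of $E$.
\end{lemma}

\begin{proof}
Let $\varepsilon\neq\varepsilon'$ be points of $E$. As $E$ is infinite, there is an open normal subgroup $U$ of $P$ with at least three orbits on $E$ and with $U\varepsilon\neq U\varepsilon'$. The orbits correspond to the boundary components of the cover of $\Sigma$ defined by $U$. Since there are at least three of them, any two are part of a basis of the first homology of this cover. Hence the stabilizers $U_\varepsilon$ and $U_{\varepsilon'}$ embed in the abelianization of $U$, and their images intersect trivially. So $P_\varepsilon\cap P_{\varepsilon'}$ is a finite subgroup of $P_\varepsilon\cong\wh\Z$, and is trivial.
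\end{proof}

\section{Profinite completions of surface--torus groups}

Throughout this section $\Gamma$ is a surface--torus group and $G=\wh\Gamma$.

\begin{lemma}\label{efficient}
The graph of groups defining $\Gamma$ is efficient.
\end{lemma}

\begin{proof}
Fix a finite quotient of each vertex group. Let $n=k!$ and let $n_e$ be the order of $a_e$ in $A_v/nA_v$. For $k$ large, $A_v/nA_v$ maps onto the chosen quotient of $A_v$, and each $n_e$ is at least $4$ and divisible by the order of $z_e$ in the chosen quotient of $Q_w$.

The quotient of $Q_w$ by the relations $z_e^{n_e}=1$ is a cocompact Fuchsian group. It is residually finite, and $z_e$ has order $n_e$ in it. So $Q_w$ has a finite quotient, mapping onto the chosen one, in which each $z_e$ has order exactly $n_e$. These quotients and the groups $A_v/nA_v$ form a graph of finite groups over $Y$ with edge groups $\Z/n_e\Z$. Its fundamental group is a virtually free, hence residually finite, quotient of $\Gamma$.

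It follows that $\Gamma$ induces the full profinite topology on the vertex groups, and so on the edge groups. The edge groups are closed in the vertex groups. Hence any given reduced word of the graph of groups stays reduced in one of these quotients, and its image lies outside the finite vertex group unless the word itself lies in the vertex group. This gives residual finiteness and the closedness of the vertex and edge groups.
\end{proof}

Thus $G$ acts on the standard profinite tree $\wh T$. Its torus vertices and its surface vertices form two clopen sets. We first show that the action is $2$-acylindrical.

\begin{proposition}\label{acyl}
Suppose that $1\neq g\in G$ fixes a vertex of $\wh T$. Then the fixed point set of $g$ either is a single surface vertex, or contains exactly one torus vertex $x$ and lies in the star of $x$.
\end{proposition}

\begin{proof}
Let $D$ be the fixed subtree. We may assume that it has more than one vertex. By Theorem \ref{trees}(c) and Lemma \ref{malnormal}, each surface vertex of $D$ is incident to exactly one edge of $D$. So the map sending an edge of $D$ to its surface vertex is a continuous bijection between compact spaces, hence a homeomorphism.

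Define a map $r$ from $D$ to its set of torus vertices as follows: it fixes the torus vertices, and it sends each edge, together with its surface vertex, to the torus vertex of that edge. Then $r$ is continuous. A partition of the torus vertices of $D$ into two non-empty clopen sets would pull back to a partition of $D$ into two clopen subgraphs. Since $D$ is connected, it has only one torus vertex.
\end{proof}

\begin{corollary}\label{adjacent}
A torus vertex $x$ and a surface vertex $y$ of $\wh T$ are adjacent if and only if $G_x\cap G_y\neq1$. Distinct vertices have distinct stabilizers.
\end{corollary}

\begin{proof}
The first statement follows from Proposition \ref{acyl}, since edge stabilizers are non-trivial. The same proposition shows that the stabilizers of distinct torus vertices intersect trivially. Stabilizers of torus vertices are abelian and those of surface vertices are not. Finally, two distinct surface vertices with the same stabilizer would have the same neighbours, giving a circuit of length $4$.
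\end{proof}

Now let $\Gamma'$ be a second surface--torus group and suppose that $\wh{\Gamma'}=G$. Then $G$ acts on a second profinite tree $\wh{T'}$.

\begin{proposition}\label{tori}
The stabilizers of the torus vertices of $\wh T$ and of $\wh{T'}$ are the same subgroups of $G$.
\end{proposition}

\begin{proof}
Let $B$ be the stabilizer of a torus vertex of $\wh{T'}$. It is not projective, so some $1\neq g\in B$ fixes a vertex of $\wh T$. As $B$ is abelian, it preserves the fixed point set of $g$. By Proposition \ref{acyl} it fixes a vertex $x$ of $\wh T$. This is not a surface vertex, again because $B$ is not projective. By symmetry $B\leq G_x\leq B_1$, where $B_1$ is the stabilizer of a torus vertex of $\wh{T'}$. Proposition \ref{acyl} for $\wh{T'}$ gives $B=B_1$, so $B=G_x$.
\end{proof}

\begin{proposition}\label{surfaces}
The stabilizers of the surface vertices of $\wh T$ and of $\wh{T'}$ are the same subgroups of $G$.
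\end{proposition}

\begin{proof}
Let $W$ and $W'$ be the spaces of surface vertices of the two trees, and let $U$ be an open normal subgroup of $G$. In the graph of groups $(\Gamma\cap U)\backslash T$, each $\sigma\in U\backslash W$ carries a finite cover $\Sigma_\sigma$ of one of the surfaces $\Sigma_w$. Every $\Sigma_w$ has a finite cover of positive genus, and all further covers have positive genus. So by Lemma \ref{efficient} all the $\Sigma_\sigma$ have positive genus when $U$ is small enough. We consider only those $U$ for which this holds for both $\Gamma$ and $\Gamma'$.

Let $K$ be the subgroup generated by the groups $U\cap G_x$, where $x$ runs over the torus vertices. It is normal in $G$, and by Proposition \ref{tori} it does not depend on the tree. Killing the torus vertex groups of $\Gamma\cap U$ also kills all its edge groups. Therefore $U/K=\wh\Pi$, where $\Pi$ is the free product of a finitely generated free group and of groups $S_\sigma$, $\sigma\in U\backslash W$. Here $S_\sigma$ is the fundamental group of the closed surface obtained by capping off the boundary of $\Sigma_\sigma$ with discs.

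Free products of free and surface groups are good in the sense of Serre (see \cite[Section 3]{GJZ}). So the rings $H^*=H^*(U/K,\F_2)$ and $H^*(\Pi,\F_2)$ coincide. The space $H^2$ has a basis $\{\eta_\sigma\}$, where $\eta_\sigma$ restricts non-trivially to $S_\sigma$ and trivially to the other factors. By Poincar\'e duality for closed surfaces, for every $\alpha\in H^1$,
$$\alpha\cup H^1=\bigoplus_{\sigma:\ \alpha|_{S_\sigma}\neq0}\F_2\,\eta_\sigma .$$
Hence the $\eta_\sigma$ are exactly the generators of the one-dimensional subspaces of the form $\alpha\cup H^1$.

The group $G$ acts on $H^*$ by conjugation, through $G/U=\Gamma/(\Gamma\cap U)$. It permutes the $\eta_\sigma$ in the same way as it permutes $U\backslash W$. The description of the set $\{\eta_\sigma\}$ by cup products involves only $U/K$, so it applies equally to $\Gamma'$. We conclude that $U\backslash W$ and $U\backslash W'$ are isomorphic $G$-sets.

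Now fix $y\in W$. The stabilizer of $Uy\in U\backslash W$ is $G_yU$. So the set
$$\{y'\in W'\mid G_{y'}U=G_yU\}$$
is non-empty. It is closed, being a union of $U$-orbits, and it decreases with $U$. By compactness some $y'$ belongs to all these sets, and then $G_{y'}=G_y$. The converse follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that the conditions are sufficient. Identify $\Sigma_w$ with $\Sigma'_w$ by an orientation preserving homeomorphism that respects the indices of the boundary components. For (i), take the automorphism of $\wh{Q_w}$ given by Lemma \ref{galois} for $\mu_w$, multiplication by $\mu_w$ on the completed edge groups at $w$, and $f_v$ on $\wh{A_v}$. By (\ref{twist}) these satisfy the hypothesis of Lemma \ref{gluing}. For (ii), use instead the identity of $\Sigma_w$ if $\mu_w=1$, and an orientation reversing homeomorphism preserving each boundary component if $\mu_w=-1$. It remains to prove necessity.

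\medskip
(i) Suppose that $\wh\Gamma=\wh{\Gamma'}=G$. By Propositions \ref{tori} and \ref{surfaces} and Corollary \ref{adjacent}, matching vertices with equal stabilizers defines a $G$-equivariant, colour preserving isomorphism between $\wh T$ and $\wh{T'}$ as abstract graphs. We identify them, and so identify $Y$ with $Y'$. The stabilizer of a surface vertex over $w$ is free profinite of rank $2g+r-1$, where $g$ is the genus of $\Sigma_w$ and $r$ is the valency of $w$. So the genera agree.

For a torus vertex $x$ over $v$, conjugation in $G$ gives an isomorphism $j_x:\wh{A_v}\to G_x$. It is independent of the conjugating element, since $G_x$ is abelian and self-normalizing. Define $j'_x:\wh{A'_v}\to G_x$ in the same way. Then $f_v=(j'_x)^{-1}j_x$ depends only on $v$.

Let $\varepsilon$ be an edge over $e$ with torus vertex $x$. Both $z(\varepsilon)=j_x(a_e)$ and $z'(\varepsilon)=j'_x(a'_e)$ generate $G_\varepsilon\cong\wh\Z$. Hence there is $\mu_e\in\wh\Z^\times$ with
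$$f_v(a_e)=\mu_ea'_e,\qquad z(\varepsilon)=z'(\varepsilon)^{\mu_e}.$$
Take a surface vertex $y$ over $w$, and for each edge $e$ at $w$ choose an edge $\varepsilon_e$ at $y$ lying over $e$. The abelianization of $G_y$ is $H_1(\Sigma_w,\wh\Z)$, and the classes $[z(\varepsilon_e)]$ are those of the oriented boundary components. So the $\wh\Z$-linear relations between them are the multiples of $\sum_e[z(\varepsilon_e)]=0$. The same is true of the classes $[z'(\varepsilon_e)]$. Since $\sum_e\mu_e[z'(\varepsilon_e)]=0$, the units $\mu_e$ at $w$ have a common value $\mu_w$. This proves (\ref{twist}).

\medskip
(ii) Suppose that $\Gamma=\Gamma'$ and apply the construction above. Each group $A'_v$ acts on the Bass--Serre tree $T$. If it contained a hyperbolic element, it would act by translations on the axis with non-trivial kernel, contradicting Proposition \ref{acyl}. So $A'_v$, being finitely generated, fixes a vertex $x$ of $T$. This is a torus vertex, because $A'_v$ is not free. By Proposition \ref{acyl}, $x$ is identified with the vertex of $T'$ fixed by $A'_v$. Thus $j_x(A_v)=\Gamma\cap G_x=j'_x(A'_v)$, that is, $f_v(A_v)=A'_v$.

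Taking a non-zero coordinate of $a'_e$ in (\ref{twist}) we now get $\mu_wn=m$ for some non-zero integers $m,n$. Then $m\wh\Z=n\wh\Z$, so $m=\pm n$ and $\mu_w=\pm1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{genus}]
Fix $\Gamma$, and let $\Gamma'$, $f_v$, $\mu_w$ be as in Theorem \ref{main}(i). Reversing the orientation of $\Sigma'_w$ changes the sign of $\mu_w$. So we may assume that $\mu_w\neq-\mu_{w'}$ for all $w,w'$. Write $\mu_e=\mu_w$ for an edge $e$ at $w$.

We claim that for each $v$ the families $(a_e)$ and $(a'_e)$, indexed by the edges at $v$, satisfy the same linear relations over $\Z$. Since $\wh\Z$ is flat over $\Z$, the $\wh\Z$-linear relations in either family are generated by the integral ones. By (\ref{twist}) the two families therefore have the same minimal dependent subfamilies. Let $\sum n_ea_e=0$ and $\sum n'_ea'_e=0$ be the primitive relations on such a subfamily. Then $n_e\mu_e=\lambda n'_e$ for some $\lambda\in\wh\Z^\times$. Hence $n_e=\pm n'_e$ and $\mu_e=\pm\lambda$. By our normalization these $\mu_e$ are all equal, so the two relations agree up to sign. Such relations span all relations over $\Q$, and the claim follows.

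Thus $a_e\mapsto a'_e$ identifies the subgroup $C_v\leq A_v$ generated by the $a_e$ with the corresponding subgroup $C'_v\leq A'_v$. Moreover, $f_v$ maps $\wh{C_v}$ onto $\wh{C'_v}$, so $A'_v/C'_v\cong A_v/C_v$. The group $\mathrm{Ext}^1_\Z(A_v/C_v,C_v)$ is finite. So there are only finitely many possibilities for $A'_v$ together with its elements $a'_e$, and hence for $\Gamma'$.

Write $A_v/C_v=R_v\oplus\Z^{k_v}$ with $R_v$ finite, and put $R=\prod_vR_v$. Let $\Gamma\to R$ be the epimorphism that projects each $A_v$ onto $R_v$ and kills the groups $Q_w$ and the stable letters. Its kernel is the following surface--torus group. It has a copy of $\Sigma_w$ for each $r\in R$, and a copy of $C_v\oplus\Z^{k_v}$ for each coset of $R_v$ in $R$. The boundary component $e$ of the $r$-th copy of $\Sigma_w$ is glued to $a_e$ in the copy indexed by $r+R_v$. This description is the same for $\Gamma'$, so the two kernels are isomorphic.
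\end{proof}

\section{Limit groups}

If $H$ is a limit group and $\langle d\rangle$ is a maximal abelian subgroup of $H$, then the \emph{extension of a centralizer} $\langle H,s\mid[d,s]=1\rangle$ is a limit group. So is the double $H*_{\langle d\rangle}H$, which embeds in it as $\langle H,sHs^{-1}\rangle$ (see \cite[Sections 3 and 4]{CG}).

Fix $N\geq3$ and put
$$c=[u_1,u_2],\qquad k=[u_3,u_4],\qquad H=\langle u_1,u_2,u_3,u_4,t\mid[c,t]=1\rangle .$$
Then $H$ is a limit group. For $q$ coprime to $N$ put $d_q=c^qt^Nk$. This element is cyclically reduced of length two in the free product $H=\langle u_1,u_2,t\rangle*\langle u_3,u_4\rangle$, so it generates its own centralizer.

\begin{lemma}\label{orbit}
If $q$ and $q'$ are coprime to $N$, then some automorphism of $\wh H$ sends $d_q$ to $d_{q'}$.
\end{lemma}

\begin{proof}
Since $\wh\Z^\times$ maps onto $(\Z/N\Z)^\times$, there are $\mu\in\wh\Z^\times$ and $\nu\in\wh\Z$ with $\mu q+N\nu=q'$. Apply Lemma \ref{galois} to a one-holed torus and compose with an inner automorphism. We get an automorphism $\theta$ of the free profinite group on $u_1,u_2$ with $\theta(c)=c^\mu$. Extend $\theta$ by fixing $u_3,u_4$ and putting $\theta(t)=c^\nu t$. This respects the relation of $H$ and defines a surjective endomorphism of $\wh H$. It is an automorphism, because finitely generated profinite groups are Hopfian. Finally, $\theta(d_q)=c^{\mu q+N\nu}t^Nk=d_{q'}$.
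\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
We have $L_q=\langle H,s\mid[d_q,s]=1\rangle$, so $L_q$ is a limit group. Its completion has the profinite presentation $\langle\wh H,s\mid[d_q,s]=1\rangle$, which is independent of $q$ up to isomorphism by Lemma \ref{orbit}.

Now $L_q$ is the surface--torus group
$$Q_1\ *_{[u_1,u_2]=c}\ A_1\ *_{qc+Nt=b}\ Q_2\ *_{b[u_3,u_4]=d}\ A_2 .$$
Here $A_1$ and $A_2$ are free abelian with bases $c,t$ and $d,s$. The free group $Q_1=\langle u_1,u_2\rangle$ is the group of a one-holed torus, and the free group $Q_2=\langle b,u_3,u_4\rangle$ is the group of a two-holed torus. The underlying graph has no non-trivial colour preserving automorphism.

By Theorem \ref{main}(ii), $L_q\cong L_{q'}$ if and only if some automorphism of $A_1$ sends $c$ to $\pm c$ and $qc+Nt$ to $\pm(q'c+Nt)$. (The condition at $A_2$ can always be met.) The automorphisms of $A_1$ preserving $\pm c$ are given by $c\mapsto\pm c$, $t\mapsto\pm t+nc$ with $n\in\Z$. So the condition is that $q\equiv\pm q'\pmod N$.
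\end{proof}

\begin{remark}
Exactly $\varphi(N)/2$ surface--torus groups have the profinite completion $\wh{L_1}$. Indeed, by Theorem \ref{main}(i) such a group has the same graph and surfaces as $L_1$, and its abelian vertex groups have rank two. Its attaching elements $c',b',d'$ are primitive, and $\langle c',b'\rangle$ has index $N$ in $A'_1$. In a suitable basis $c',t'$ we have $b'=qc'+Nt'$ with $q$ coprime to $N$, so the group is $L_q$.
\end{remark}

For Theorem \ref{not limit} we need a restriction on equations in free groups. It is an application of the counting quasimorphisms of Brooks \cite{Bro}.

\begin{lemma}\label{equation}
Let $g_1,g_2$ be non-trivial elements of a free group that are not proper powers, and let $k_1,k_2$ be commutators. If $g_1^{m_1}k_1=g_2^{m_2}k_2$, then one of the integers $m_1$, $m_2$, $m_1-m_2$, $m_1+m_2$ has absolute value at most $24$.
\end{lemma}

\begin{proof}
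Let $\omega_i$ be a cyclically reduced word conjugate to $g_i$. By symmetry we may assume that $|\omega_1|\geq|\omega_2|$. Choose $\omega_1$ lexicographically least among its cyclic permutations. As it is not a proper power, it is a Lyndon word, and so no non-empty proper prefix of $\omega_1$ is a suffix of $\omega_1$ \cite[Section 5.1]{Lo}. Thus distinct occurrences of $\omega_1$ in a word cannot overlap, and the same holds for $\omega_1^{-1}$.

Let $h_0(g)$ be the number of occurrences of $\omega_1$ in the reduced word $g$ minus the number of occurrences of $\omega_1^{-1}$. Then $h_0(g^{-1})=-h_0(g)$. If there is no cancellation in the product $ab$, then $|h_0(ab)-h_0(a)-h_0(b)|\leq1$. In general write $a=a_0r$, $b=r^{-1}b_0$ and $ab=a_0b_0$, all without cancellation, to get $|h_0(ab)-h_0(a)-h_0(b)|\leq3$.

By \cite[Section 2.2 and Lemma 2.58]{Cal}, the function $h(g)=\lim_n h_0(g^n)/n$ is invariant under conjugation and satisfies
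$$h(g^n)=nh(g)\quad(n\in\Z),\qquad |h(ab)-h(a)-h(b)|\leq6 .$$
In particular $|h(k_i)|\leq6$. So $h(g_i^{m_i}k_i)$ differs from $m_ih(g_i)$ by at most $12$, and
$$|m_1h(g_1)-m_2h(g_2)|\leq24 .$$

We have $h(g_1)=1$, since $\omega_1$ occurs exactly $n$ times in $\omega_1^n$ and is not conjugate to its inverse. If neither $\omega_1$ nor $\omega_1^{-1}$ occurs in a positive power of $\omega_2$, then $h(g_2)=0$. Suppose that one of them does occur. If $|\omega_2|<|\omega_1|$, this word would have period $|\omega_2|$, so a non-empty proper prefix of it would be a suffix. Hence $|\omega_2|=|\omega_1|$, the element $g_2$ is conjugate to $g_1^{\pm1}$, and $h(g_2)=\pm1$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{not limit}]
Take $N=101$. Let $H'$ be a second copy of $H$, whose elements are denoted by primes, and put
$$L=H*_{d_{25}=d'_{25}}H',\qquad M=H*_{d_{25}=d'_{50}}H' .$$
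The group $L$ is a double of $H$, so it is a limit group. Lemma \ref{orbit}, applied to $H'$, gives $\wh L\cong\wh M$.

Both $L$ and $M$ are surface--torus groups. Their abelian vertex groups are $\langle c,t\rangle$ and $\langle c',t'\rangle$. Their surfaces are two one-holed tori and a surface of genus two with two boundary components, obtained by gluing the two copies of the two-holed torus. So $M$ is finitely presented and torsion free, and it is residually finite by Lemma \ref{efficient}. By Corollary \ref{genus}, $L$ and $M$ have isomorphic subgroups of finite index.

By the normal form for amalgamated products, $[c,c']\neq1$ in $M$. We show that every homomorphism $\rho$ from $M$ to a free group kills this element. If not, then $g_1=\rho(c)$ and $g_2=\rho(c')$ are non-trivial commutators. By Sch\"utzenberger's theorem \cite{Sch}, a non-trivial commutator in a free group is not a proper power. So each $g_i$ generates its own centralizer, and $\rho(t)\in\langle g_1\rangle$, $\rho(t')\in\langle g_2\rangle$. The relation $d_{25}=d'_{50}$ becomes
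$$g_1^{m_1}\rho(k)=g_2^{m_2}\rho(k'),\qquad m_1\equiv25,\quad m_2\equiv50\pmod{101}.$$
The integers $m_1$, $m_2$, $m_1-m_2$, $m_1+m_2$ are congruent modulo $101$ to $25$, $50$, $-25$, $-26$ respectively. So all four have absolute value at least $25$, contradicting Lemma \ref{equation}. Hence $M$ is not residually free.
\end{proof}

\end{document}
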